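# Linear equations in primes in intervals of length $X^{4/7+\varepsilon}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Möbius function, and the von Mangoldt function minus its Cramér model, are orthogonal to nilsequences in every interval $(X,X+X^{4/7+\varepsilon}]$. This gives Gowers uniformity and the asymptotic formula for linear equations in primes in these intervals. The best previous exponent was $3/5$. The main new tool is an inverse theorem for trilinear sums in which no subproduct of the variables lies in the Type II range.

## 1. Introduction

Put $y_0=\exp(\log^{1/10}X)$ and $\Lambda^\sharp(n)=\prod_{p<y_0}\frac p{p-1}1_{p\nmid n}$. Terminology for nilsequences follows [MSTT, §2].

**Theorem 1.** *Let $d\ge1$, $A,\varepsilon>0$, $X\ge 3$ and $X^{4/7+\varepsilon}\le H\le X$. Let $G/\Gamma$ be a filtered nilmanifold of degree and dimension at most $d$ and complexity at most $\log^AX$. Let $F:G/\Gamma\to\mathbb C$ have Lipschitz norm at most $\log^AX$, and let $g:\mathbb Z\to G$ be a polynomial sequence. Then, for $f\in\{\mu,\Lambda-\Lambda^\sharp\}$ and every arithmetic progression $\mathcal P\subset(X,X+H]$,*
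$$\sum_{n\in\mathcal P}f(n)F(g(n)\Gamma)\ll_{A,d,\varepsilon}H\log^{-A}X.$$

**Corollary 2.** *Let $X^{4/7+\varepsilon}\le H\le X^{1-\varepsilon}$ and $X\to\infty$.*

1. *For each fixed $s$, both $\mu$ and $\Lambda-\Lambda^\sharp$ have $U^s(X,X+H]$ norm $o(1)$.*
2. *Let $\Psi=(\psi_1,\dots,\psi_t)$ be integer affine forms on $\mathbb Z^d$. Suppose that the linear parts are bounded, nonzero and pairwise independent, and that the constant terms are $O(X)$. For convex $K\subset(X,X+H]^d$,*
$$\sum_{\mathbf n\in K\cap\mathbb Z^d}\prod_i\Lambda(\psi_i(\mathbf n))=\operatorname{vol}\big(K\cap\Psi^{-1}(\mathbb R_{>0}^t)\big)\prod_p\beta_p+o(H^d),$$
*where $\beta_p=\mathbb E_{\mathbf n\in(\mathbb Z/p\mathbb Z)^d}\prod_i\frac p{p-1}1_{p\nmid\psi_i(\mathbf n)}$.*
3. *In particular, the Hardy–Littlewood asymptotic holds for the number of representations of an odd $N$ as $p_1+p_2+p_3$ with $|p_i-N/3|\le N^{4/7+\varepsilon}$.*

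The corollary follows from the theorem by the deduction in [MSTT, §§9–10]. That deduction uses the exponent only through the discorrelation estimate, and we do not repeat it.

### Previous results

Zhan [Z] obtained the exponent $5/8$ for linear phases. Huang [Hu] obtained $3/4$ for minor arc monomial phases, and Matomäki and Shao [MS] obtained $2/3$ for all polynomial phases. Matomäki, Shao, Tao and Teräväinen [MSTT] reached $5/8$ for nilsequences. The best previous exponent in Theorem 1 and Corollary 2 is $3/5$, due to Matomäki, Pandey, Pliego, Teräväinen and Wang [MPPTW]. For $\mu$ with a weak saving, $3/5$ is already in [MSTT].

For linear phases only, Pliego and Wang [PW] reached $0.58$. They save a small power of the logarithm for $\mu$, and they exclude an enlarged set of major arcs for $\Lambda$. They obtain part 3 of the corollary with exponent $0.58$ under a fourth moment hypothesis. Since $4/7=0.5714\ldots$, our unconditional result is new even for linear phases.

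Two configurations in Heath-Brown's identity block the earlier nilsequence arguments at $3/5$:

- five factors of size $X^{1/5}$, for which no Type I, I$_2$ or II estimate applies [PW, §1.1];
- four factors of size $X^{1/4}$, twisted by $n^{it}$ with $t$ large [MPPTW, §1.5].

We treat the first in Proposition 9 and the second in Lemma 12.

### Method

The starting point is the mechanism of Huang's Type I and II estimates [Hu, §§3–4], which develop Kumchev's [K]. One reduces to many short unweighted exponential sums, and each large sum supplies a rational approximation. These approximations must agree, because their discrepancy is an integer of absolute value less than one.

We apply this mechanism to integer *polynomials* in several variables. A sixth moment turns a trilinear sum into unweighted sums over thin neighbourhoods of hyperbolas in $\mathbb Z^6$. On many short pieces of such a neighbourhood, the phase is close to an integer polynomial. We show that these polynomials agree. The resulting approximation extends along the whole hyperbola, outside the range of summation, to places where the variables separate.

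Other ideas are borrowed as follows. Cutting a hyperbola into nearly linear pieces, and the Furstenberg–Weiss commutator argument, come from [MSTT]. The trace of $(\mathcal M\mathcal M^*)^3$ is used in [GM]. Propagating phase relations across scales is in the spirit of Walsh's contagion method, as developed in [MRSTT].

## 2. Conventions and quoted results

By subdivision we may assume that $\varepsilon<1/100$ and $H=X^{4/7+\varepsilon}$. We use only $\log y_0\asymp\log^{1/10}X$. Put
$$I=(X,X+H],\qquad T=X/H,\qquad J=X^{\varepsilon/100},\qquad\text{so that}\qquad X^3=T^7J^{700}.$$

We write $Y\lesssim Z$ for $|Y|\le Z\log^{O(1)}X$. A quantity is *negligible* if it is $O_A(H\log^{-A}X)$ for every $A$. All polynomials have bounded degree, and *integer polynomial* means one with integer coefficients. A sequence is *divisor-bounded* if it is $\lesssim\tau(n)^{O(1)}$. By Shiu's bound, such a sequence has mean absolute value $\lesssim1$ on intervals of length at least $X^c$ in $[1,X^{O(1)}]$. Progressions $\mathcal P\subset I$ may be assumed to have modulus $\lesssim1$.

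A *test function* is a function $\varphi$ of one of two kinds:

- **(a)** $\varphi(n)=e(P(n))$, with $P$ a real polynomial.
- **(b)** $\varphi(n)=F(g(n)\Gamma)$, where $G$ is nonabelian with one-dimensional centre, $|F|\le1$, and $F$ has a nontrivial central frequency. The complexity, Lipschitz norm and frequency are $\lesssim1$.

A polynomial is *flat* if, after subtracting an integer polynomial, it has oscillation $\lesssim1$ on $I$. We call $\varphi$ *rational* if

- in case (a), $qP$ is flat for some integer $1\le q\lesssim1$;
- in case (b), $\eta\circ g$ is flat for some nontrivial horizontal character $\eta$ with $|\eta|\lesssim1$.

In case (a), we call $\varphi$ *structured* if there are $q\lesssim1$ and $|t|\le X^{O(1)}$ such that $\varphi(n)n^{-it}$ has total variation $\lesssim1$ on each residue class modulo $q$ in $I$. In case (b), structured means rational. Rational functions are always structured.

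A sequence $c$ *correlates* with $\varphi$ if $|\sum_{n\in\mathcal P}c(n)\varphi(n)|\gtrsim H$ for some progression $\mathcal P\subset I$.

We use the following known results.

**(M) Type I and II inverse theorems** [MSTT, Theorem 4.2(i)–(iii)]. Let $\alpha,\beta$ be divisor-bounded, and suppose $\alpha*\beta$ correlates with $\varphi$. If $\alpha$ is supported on $[1,O(H/J)]$ and $\beta$ is the indicator of an interval, then $\varphi$ is rational. If $\alpha$ is supported on $TJ\ll a\ll H/J$, then $\varphi$ is structured.

**(F) Factorization** [GT, Theorem 10.2 and erratum]. Consider a polynomial sequence on a box in $\mathbb Z^r$ with all sides at least $J^{1/2}$, and a nilmanifold of complexity at most $M_0$, where $2\le M_0\lesssim1$. Fix $B$. Then there are $M_0\le M\lesssim1$ and a factorization $g_{\rm sm}g'g_{\rm rat}$ into polynomial sequences such that:

- $g_{\rm sm}$ is $M$-smooth on the box;
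- $g_{\rm rat}$ is $M$-rational and periodic modulo $\Gamma$, with period $M^{O(1)}$;
- $g'$ is totally $M^{-B}$-equidistributed in the nilmanifold of an $M$-rational connected subgroup $G'$.

**(P) Polynomial inequalities.** Let $R$ be a polynomial and $K$ a convex body. On a dilate of $K$ by a factor $y\ge1$ about one of its points, $R\ll y^{O(1)}\sup_K|R|$. Derivatives along vectors of $K-K$ are $\ll\sup_K|R|$ on $K$ (Markov's inequality). If $E\subset K$ has relative measure $\delta$, then $\sup_K|R|\ll\delta^{-O(1)}\sup_E|R|$ (the Remez inequality [BG]).

**(L) Lattice points.** Let $K\subset\mathbb R^r$ be a symmetric convex body and $Y\ge1$. Let $b$ count the nonzero $k\in\mathbb Z^r$ with $\sup_{v\in K}|k\cdot v|\le Y$. Any translate of $O(1)K$ contains $O((1+b)\operatorname{vol}K)$ lattice points. If $b=0$, then $\mathbb Z^r$ has a basis with
$$\|v_i\|_K\ll1/Y,\qquad\Big\|\sum u_iv_i\Big\|_K\asymp\max_i|u_i|\,\|v_i\|_K\quad(u\in\mathbb R^r).$$
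The first assertion follows from Poisson summation with a band-limited majorant. The second follows from Mahler's transference theorem and basis reduction.

## 3. The decomposition

Apply Heath-Brown's identity [HB] of order $10$ and a smooth partition of unity. On $[X,2X]$ this writes $\Lambda$ and $\mu$ as sums of $\lesssim1$ *components*. Each component is a convolution of at most $20$ factors supported on intervals $[N_i,2N_i]$, with $\prod N_i\asymp X$.

Each factor is a smooth weight $w_i$, with $w_i\lesssim1$ and $w_i'\lesssim1/N_i$, possibly multiplied by $\mu1_{[1,(2X)^{1/10}]}$. When bounding a component, partial summation lets us replace each $w_i$ by the indicator of an interval.

By the fundamental lemma of the sieve, $\Lambda^\sharp=\alpha*1$ up to an error that is negligible in $\ell^1(I)$. Here $\alpha\lesssim1$ is supported on $[1,X^{1/10}]$. We count $\alpha*1$ as a Type I component.

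**Lemma 3.** *Every Heath-Brown component has one of the following types.*

- **I.** *Some $N_i\ge TJ$.*
- **II.** *All $N_i<TJ$, and the factors split into two groups, each with product of lengths at least $TJ$.*
- **I$_3$.** *Three of the lengths satisfy $N_1,N_2,N_3>T^{1/2}J^2$ and $N_1N_2N_3\ge T^2J^{10}$.*
- **III.** *One factor has length $S\le T^{1/2}J^2$, and the others split into two groups of lengths $M_1,M_2\le TJ$.*

*Proof.* Suppose that I and II fail, and order the lengths as $N_1\ge N_2\ge\cdots$.

If $N_2N_3<TJ$, take the least $j\geq 4$ with $N_2\cdots N_j\ge TJ$. It exists because $X/N_1>H/J$. The remaining lengths have product less than $TJ$. So III holds with $S=N_j\le(TJ)^{1/2}$ and $M_1=N_2\cdots N_{j-1}$.

If $N_2N_3\ge TJ$, the other lengths have product less than $TJ$, so $N_2N_3\gg X/(TJ)$. If $N_3\le T^{1/2}J^2$, then III holds with $S=N_3$ and $M_1=N_2$. Otherwise I$_3$ holds, since $N_1N_2N_3\ge(N_2N_3)^{3/2}\gg T^2J^{348}$. ∎

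## 4. Sums over tubes

We treat two settings together. Each has an action of $\lambda\in\mathbb R_{>0}^h$ on $\mathbb R^r$ and invariant monomials $n_1,\dots,n_\ell$. The coefficients $s,s_\nu$ are positive integers.

- **Three variables.** Here $(r,h,\ell)=(3,2,1)$,
$$\lambda\cdot z=(\lambda_1z_1,\lambda_2z_2,z_3/(\lambda_1\lambda_2)),\qquad n_1(z)=sz_1z_2z_3.$$
- **The hexagon.** Here $(r,h,\ell)=(6,1,6)$ and $n_\nu(z)=s_\nu z_\nu z_{\nu+1}$, with indices modulo $6$. The action multiplies odd coordinates by $\lambda$ and divides even coordinates by $\lambda$.

Let $\mathfrak a$ be the tangent space at $(1,\dots,1)$ to its orbit. For $p\in\mathbb R_{>0}^r$ put
$$K_p=\{(p_i\xi_i)_i:\ |\xi|\le T^{-1/2},\ \operatorname{dist}(\xi,\mathfrak a)\le T^{-1}\},\qquad V(p)=p_1\cdots p_rT^{h-r}.$$
Then $\operatorname{vol}K_p\asymp T^{-h/2}V(p)$. Let $\|R\|_p$ be the oscillation of a polynomial $R$ on the *window* $p+K_p$. The action maps windows to windows, so $\|R\|_{\lambda\cdot p}=\|R\|_p$ when $R$ is invariant.

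If $|\lambda-1|\ll T^{-1/2}$, second order terms are $O(1/T)$. So each of the windows at $p$ and $\lambda\cdot p$ lies in a bounded dilate of the other. By (P), every polynomial $R$ satisfies
$$\|R\|_{\lambda\cdot p}\asymp\|R\|_p\qquad(|\lambda-1|\ll T^{-1/2}).\tag{1}$$

Let $b(p)$ be the number $b$ in (L) for $K=K_p$ and $Y=J$. Call $p$ *good* if $b(p)=0$. At a good point,
$$\|Z\|_p\gg J\quad\text{for every nonconstant integer polynomial }Z.\tag{2}$$
Indeed, with $v_i$ as in (L), the top degree part of $u\mapsto Z(p+\sum u_iv_i)$ is a nonzero integer polynomial. The cube $|u_i|\le cJ$ maps into the window, which gives (2).

Fix a cube $\mathcal Q=[1/C,C]^h$ with $C$ large, and put $B(p)=\int_{\mathcal Q}b(\lambda\cdot p)\,d\lambda$.

**Lemma 4 (local approximations agree).** *Let $\Phi$ be an invariant polynomial, and let $\mathcal G\subset\mathcal Q$ have measure $\gtrsim1$. Suppose that for each $\lambda\in\mathcal G$, the bound (2) holds at $\lambda\cdot p$, and $\|\Phi-Z_\lambda\|_{\lambda\cdot p}\lesssim1$ for some integer polynomial $Z_\lambda$. Then $\|\Phi-Z\|_p\lesssim1$ for some invariant integer polynomial $Z$.*

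*Proof.* Let $\delta$ be the density of $\mathcal G$, and let $Q\lesssim1$ bound the given oscillations. Repeatedly choose a dyadic subcube in which $\mathcal G$ is densest. This gives cubes $\mathcal Q=\mathcal Q_0\supset\dots\supset\mathcal Q_m$, the last of side $\asymp T^{-1/2}$, in each of which $\mathcal G$ has density at least $\delta$.

Choose $\lambda_0\in\mathcal G\cap\mathcal Q_m$ and put $R=\Phi-Z_{\lambda_0}$. For fixed $z,z'$, the function $R(\lambda\cdot z)-R(\lambda\cdot z')$ is a Laurent polynomial in $\lambda$ of bounded degree. Hence the dilation and Remez inequalities apply to $\lambda\mapsto\|R\|_{\lambda\cdot p}$ on subcubes of $\mathcal Q$.

Let $Q'=C_1\delta^{-C_1}Q$ with $C_1$ large. We claim that $\|R\|_{\lambda\cdot p}\le Q'$ on every $\mathcal Q_j$. For $j=m$ this follows from (1).

Suppose it holds on $\mathcal Q_j$. Then $\|R\|_{\lambda\cdot p}\ll Q'$ on $\mathcal Q_{j-1}$. For $\lambda\in\mathcal G\cap\mathcal Q_{j-1}$ we get
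$$\|Z_\lambda-Z_{\lambda_0}\|_{\lambda\cdot p}\ll Q'=o(J).$$
By (2), $Z_\lambda-Z_{\lambda_0}$ is constant. So $\|R\|_{\lambda\cdot p}\le Q$ on $\mathcal G\cap\mathcal Q_{j-1}$. The Remez inequality now restores the same bound $Q'$ on all of $\mathcal Q_{j-1}$, proving the claim.

Let $Z$ be the sum of the invariant monomials of $Z_{\lambda_0}$. Then $\Phi-Z$ is the invariant part of $R$. By linear independence of Laurent monomials, this part is a fixed finite linear combination of polynomials $R(\lambda\cdot z)$ with $\lambda\in\mathcal Q$. Therefore $\|\Phi-Z\|_p\ll Q'$. ∎

Write $\varphi_\nu=\varphi$ for odd $\nu$ and $\varphi_\nu=\overline\varphi$ for even $\nu$. A tuple of polynomials $(P_1,\dots,P_\ell)$ is *admissible* if

- in case (a), $P_\nu=(-1)^{\nu-1}qP$ with $1\le q\lesssim1$;
- in case (b), $P_\nu=\eta_\nu\circ g$ for horizontal characters $|\eta_\nu|\lesssim1$ that are not all trivial, and, when $\ell=6$, at least one $\eta_\nu$ is trivial.

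**Lemma 5.** *Let $\ell\in\{1,6\}$, and let $m_1,\dots,m_\ell$ be integer polynomials on a box with sides at least $J^{1/2}$. Suppose that $|\mathbb E_u\prod_\nu\varphi_\nu(m_\nu(u))|\gtrsim1$. Then, for some admissible tuple, $\sum_\nu P_\nu(m_\nu(u))$ is an integer polynomial plus a polynomial of oscillation $\lesssim1$ on the box.*

*Proof.* Case (a) is the multidimensional Weyl inverse theorem [GT, erratum, Proposition 2.2].

In case (b), apply (F) to $(g(m_\nu(u)))_\nu$ in $G^\ell$, with the filtration stretched to allow for the degrees of the $m_\nu$. Take $M_0$ and $B$ large.

Suppose that $G'$ contains $Z(G)\times\{1\}^{\ell-1}$. Let $\widetilde F=F\otimes\overline F\otimes\cdots$. For any $a$ and rational $c$, the function $x\mapsto\widetilde F(axc\Gamma^\ell)$ has mean zero on the corresponding quotient of $G'$, because this central subgroup acts on it by a nontrivial character. Split the box into products of progressions on which $g_{\rm sm}$ is almost constant and $g_{\rm rat}\Gamma^\ell$ is constant. Equidistribution then contradicts the hypothesis. So $G'$ does not contain this subgroup.

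If $\ell=1$, it follows that $G'$ is proper. If $\ell=6$, then $G'$ cannot project onto both the coordinates $\{1,2,3,4,5\}$ and the coordinates $\{1,2,3,4,6\}$. Otherwise, for all $x,y\in G$, it would contain elements
$$(x,1,1,1,1,*)\quad\text{and}\quad(y,1,1,1,*,1),$$
and hence their commutator $([x,y],1,1,1,1,1)$. This is impossible, since the one-dimensional centre lies in $[G,G]$.

Thus some projection of $G'$, omitting a coordinate if $\ell=6$, is a proper rational subgroup. It is annihilated by a nontrivial horizontal character of size $\lesssim1$. Apply this character to the factorization, and multiply by an integer $\lesssim1$ to clear the denominators coming from $g_{\rm rat}$. ∎

**Proposition 6.** *Let $\Omega$ be the set of $z\in\mathbb Z^r$ such that every $n_\nu(z)\in\mathcal P$ and each $z_i$ lies in a given positive interval whose endpoints have bounded ratio. Let $p\in\Omega$. Then*
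$$|\Omega|\ll V(p)(1+B(p)).$$
*If also $B(p)\le J^{-1/2}$ and $|\sum_{z\in\Omega}\prod_\nu\varphi_\nu(n_\nu(z))|\gtrsim V(p)$, then*
$$\Big\|\sum_\nu P_\nu\circ n_\nu-Z\Big\|_p\lesssim1$$
*for some admissible tuple and some invariant integer polynomial $Z$.*

*Proof.* Each $z\in\Omega$ equals $\lambda(z)\cdot p$ up to relative errors $O(1/T)$, where $\lambda(z)=(z_i/p_i)_{i\le h}\in\mathcal Q$. Divide $\mathcal Q$ into cells $c$ of side $\asymp T^{-1/2}$. In each cell choose $\lambda$ minimizing $b(\lambda\cdot p)$, and put $p_c=\lambda\cdot p$. Then $\sum_cb(p_c)\ll T^{h/2}B(p)$.

The set $\Omega_c=\{z\in\Omega:\lambda(z)\in c\}$ lies in $p_c+O(1)K_{p_c}$. By (L),
$$|\Omega_c|\ll T^{-h/2}V(p)(1+b(p_c)).$$
This proves the first assertion. It also shows that cells with $p_c$ not good contribute $O(V(p)B(p))$. Under the second hypothesis, there are therefore $\gtrsim T^{h/2}$ cells such that $p_c$ is good and the sum over $\Omega_c$ has size $\gtrsim\operatorname{vol}K_{p_c}$.

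Fix such a cell, write $K=K_{p_c}$, and take the basis $v_i$ from (L). Let $q_0$ be the modulus of $\mathcal P$, let $\sigma=\log^{-C_2}X$ with $C_2$ large, and put
$$L_i=\lfloor\sigma/(q_0\|v_i\|_K)\rfloor\ge J^{1/2}.$$
Tile $\mathbb Z^r$ by translates of $\{q_0\sum u_iv_i:1\le u_i\le L_i\}$. Each tile has $K$-diameter $O(\sigma)$, and the congruences defining $\Omega_c$ are constant on it.

The other conditions defining $\Omega_c$ are $O(1)$ polynomial inequalities. If one of these polynomials changes sign on a tile meeting $\Omega_c$, then near that tile it is $O(\sigma)$ times its supremum on the window, by Markov's inequality. By the Remez inequality, the fundamental parallelepipeds at the points of all such tiles have total volume $O(\sigma^{c'}\operatorname{vol}K)$, for some $c'>0$. We may discard these tiles. Some tile contained in $\Omega_c$ then has average of size $\gtrsim1$.

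Apply Lemma 5 to this tile. The coordinates $u_i$ are affine functions of $z$ with coefficients in $q_0^{-1}\mathbb Z$. After multiplying by a power of $q_0$, we therefore obtain an integer polynomial in $z$. The convex hull of the tile contains a translate of $c''\sigma K$, so (P) extends the oscillation bound to the whole window.

There are $\lesssim1$ admissible tuples, so one tuple serves $\gtrsim T^{h/2}$ cells. By (1), Lemma 4 applies to the union of these cells. ∎

**Lemma 7.** *Let $S^2\ll H/J$.*

1. *Let $s,s'\asymp S$, and let $Z,Z'$ be integer polynomials such that $Z(n/s)-Z'(n/s')$ has oscillation $\lesssim1$ on $I$. Then $\gcd(s,s')^{\deg Z}Z(n/s)$ is an integer polynomial.*
2. *Let $P$ be a real polynomial. Suppose that for $\gtrsim S$ integers $s\asymp S$ there is an integer polynomial $Z_s$ such that $P(n)-Z_s(n/s)$ has oscillation $\lesssim1$ on $I$. Then $qP$ is flat for some $1\le q\lesssim1$.*

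*Proof.* If the difference in part 1 had degree $j\ge1$, its leading coefficient would have size at least $(ss')^{-j}$. Its oscillation would then be $\gg(H/S^2)^j\gg J$. So the difference is constant, and the $j$th coefficient of $Z(n/s)$ has denominator dividing both $s^j$ and $s'^j$.

Only $O(S^2/Q)$ pairs $s,s'\asymp S$ have gcd greater than $Q$. So in part 2, two of the given integers, possibly equal, have gcd $\lesssim1$. Apply part 1. ∎

## 5. Three unweighted variables

**Proposition 8.** *If a Type I$_3$ component correlates with $\varphi$, then $\varphi$ is rational.*

*Proof.* The three long factors may be taken to be indicators of intervals. Combine the other factors into $\alpha(s)$, with $s\asymp S=X/(N_1N_2N_3)$. Then $S^2\le X^2/T^4\le H/J$. By Shiu's bound, the terms with $|\alpha(s)|>Q$ contribute $\lesssim H/Q$. We may therefore assume $\alpha\lesssim1$.

We bound $B(p)$ when $p_i\asymp N_i$. A vector $k$ counted by $b(p')$, where $p'=\lambda\cdot p$, satisfies
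$$k_ip_i'\ll JT,\qquad k_ip_i'-k_jp_j'\ll JT^{1/2}.$$
Since $N_i>J^2T^{1/2}$, all $k_i$ are nonzero, and $|k_i|N_i\asymp U$ for a common $U\ll JT$. For dyadic $U$ there are $O(U^3/(N_1N_2N_3))$ such vectors. Each fixes $p_1'/p_2'$ and $p_1'/p_3'$ up to relative error $O(JT^{1/2}/U)$, so it restricts $\lambda$ to a set of measure $O(J^2T/U^2)$. Hence
$$B(p)\ll\frac{J^3T^2}{N_1N_2N_3}\le J^{-7}.$$

We have $V(p)\asymp H/S$. By Proposition 6, the inner sum for each $s$ is $O(H/S)$. It therefore has size $\gtrsim H/S$ for $\gtrsim S$ values of $s$. Apply the second part of Proposition 6 to these values, and pigeonhole the admissible polynomial $P_1$.

Invariant polynomials are polynomials in $z_1z_2z_3$. Varying $z_1$ alone shows that $P_1(n)-Z_s(n/s)$ has oscillation $\lesssim1$ on $I$, for an integer polynomial $Z_s$. Lemma 7 completes the proof. ∎

## 6. The trilinear inverse theorem

**Proposition 9.** *Let $\alpha,\beta,\gamma$ be divisor-bounded and supported on $m\asymp M_1$, $m'\asymp M_2$ and $s\in[S,2S]$ respectively, where*
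$$M_1M_2S\asymp X,\qquad M_1,M_2\le TJ,\qquad S\le T^{1/2}J^2.$$
*If $\alpha*\beta*\gamma$ correlates with $\varphi$, then $\varphi$ is structured.*

*Proof.* Truncating as in Proposition 8 and rescaling, we may assume that the coefficients are bounded by $1$. Put $\rho=T^2S/X$ and $\mathcal N=S^6/T$. The hypotheses give
$$\rho\gg J^{-2},\qquad\rho^3S^3=J^{-700}\mathcal N,\qquad S^3/T\gg J^{694}.\tag{3}$$

For $\mathbf s\in([S,2S]\cap\mathbb Z)^6$, let $\Omega_{\mathbf s}$ be the hexagon set of Proposition 6. The odd and even coordinates range over fixed intervals containing the supports of $\alpha$ and $\beta$ respectively. Let $\mathcal E$ be the set of $\mathbf s$ with $\Omega_{\mathbf s}\neq\varnothing$, and choose $p=p_{\mathbf s}\in\Omega_{\mathbf s}$.

Since $n_1n_3n_5/(n_2n_4n_6)=s_1s_3s_5/(s_2s_4s_6)$, every $\mathbf s\in\mathcal E$ satisfies
$$s_1s_3s_5-s_2s_4s_6\ll S^3/T.\tag{4}$$
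We record two consequences.

- **(E1)** By Shiu's bound, each odd triple $(s_1,s_3,s_5)$ extends to $\lesssim S^3/T$ tuples, and so does each even triple. Hence $|\mathcal E|\lesssim\mathcal N$. Any set of $\gtrsim\mathcal N$ tuples involves $\gtrsim S^3$ odd triples and $\gtrsim S^3$ even triples.
- **(E2)** Given four of the entries, with $s_\nu,s_{\nu+1}$ omitted, the fraction $s_\nu/s_{\nu+1}$ has $O(1+S^2/T)=O(J^4)$ possible values.

**Step 1: most windows are good.** We claim that for each $\omega\in\{1,T/M_1,M_2/T\}$,
$$\sum_{\mathbf s\in\mathcal E}B(\omega\cdot p_{\mathbf s})\ll\mathcal N/J.\tag{5}$$

Put $p'=\omega\cdot p_{\mathbf s}$, $M_1'=\omega M_1$ and $M_2'=M_2/\omega$. Then $K_i:=J^2T/M_i'\ge1$ and $K_1K_2\asymp J^4\rho$. A vector $k$ counted by $b(\lambda\cdot p')$ has odd entries $O(K_1)$ and even entries $O(K_2)$. It also satisfies
$$\lambda L_{\rm o}-\lambda^{-1}L_{\rm e}\ll JT^{1/2},\qquad L_{\rm o}=\sum_{\nu\text{ odd}}k_\nu p_\nu',\quad L_{\rm e}=\sum_{\nu\text{ even}}k_\nu p_\nu'.$$

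By symmetry, assume $\kappa=\max(|k_1|,|k_3|,|k_5|)\ge1$. We have
$$L_{\rm o}=p_1'L+O(J^2),\qquad L=k_1+k_3\frac{s_1}{s_2}+k_5\frac{s_6}{s_5}.$$
So $\lambda$ is restricted to a set of measure $\ll\min(1,\kappa\Delta/|L|)$, where $\Delta=JT^{1/2}/(\kappa M_1')$.

We sum this bound over $\mathbf s$. Rotating the hexagon by two steps if necessary, we may assume that $\gcd(s_3,s_4)$ is at most both $\gcd(s_1,s_2)$ and $\gcd(s_5,s_6)$. By (E2), the other four entries then leave
$$\ll J^4\min\{\gcd(s_1,s_2),\gcd(s_5,s_6)\}$$
choices for $(s_3,s_4)$. Recall that $\sum_{s,s'\le2S}\gcd(s,s')\lesssim S^2$.

If $|k_3|>\kappa/8$, bound the minimum of the gcds by $\gcd(s_5,s_6)$ and sum over $s_1$ first. The values of $L$ are spaced $\gg\kappa/S$ apart, so this inner sum is $\lesssim1+\Delta S$. If $|k_5|>\kappa/8$, argue in the same way with $s_6$. Otherwise $|L|\ge\kappa/2$. In all cases the sum over $\mathbf s$ is $\lesssim J^4S^3(1+\Delta S)$.

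Since $\Delta S\le JK_1/\kappa$, summing over $k$ gives
$$\lesssim J^5(K_1K_2)^3S^3\ll J^{17}\rho^3S^3.$$
By (3), this proves (5).

**Step 2: the sixth moment.** Consider the matrix
$$\mathcal M(m,m')=\sum_s\gamma(s)1_{\mathcal P}(smm')\varphi(smm').$$
By hypothesis its operator norm is $\gtrsim H/(M_1M_2)^{1/2}$. Put $V=(M_1M_2)^3/T^5\asymp V(p_{\mathbf s})$. Expanding the trace gives
$$\sum_{\mathbf s\in\mathcal E}\Big|\sum_{z\in\Omega_{\mathbf s}}\prod_\nu\varphi_\nu(n_\nu(z))\Big|\ \ge\ \operatorname{tr}\big((\mathcal M\mathcal M^*)^3\big)\ \gtrsim\ \frac{H^6}{(M_1M_2)^3}\ \asymp\ V\mathcal N.$$

Each inner sum is $O(V(1+B(p_{\mathbf s})))$. By (5), the tuples with $B(\omega\cdot p_{\mathbf s})>J^{-1/2}$ for one of the three values of $\omega$ contribute $O(V\mathcal NJ^{-1/2})$. Discard them. By (E1), $\gtrsim\mathcal N$ of the remaining tuples have inner sum of size $\gtrsim V$.

Apply Proposition 6 and pigeonhole. We obtain a single admissible tuple $(P_\nu)$ and a set $\mathcal E'$ of $\gtrsim\mathcal N$ tuples with the following property. For each $\mathbf s\in\mathcal E'$ there is an invariant integer polynomial $Z$ such that
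$$R(z):=\sum_\nu P_\nu(s_\nu z_\nu z_{\nu+1})-Z(z)\quad\text{satisfies}\quad\|R\|_p\lesssim1.\tag{6}$$

**Step 3: separating the variables.** Since $R$ is invariant, the bound (6) holds at every point of the orbit of $p$. Because $B((T/M_1)\cdot p)\le J^{-1/2}$, this orbit contains a good point $p'$ whose odd coordinates are $\asymp T$. The odd unit vectors lie in $O(1)K_{p'}$.

Let $i\ne j$ be odd. No $n_\nu$ involves both $z_i$ and $z_j$, so $\partial_i\partial_jZ=-\partial_i\partial_jR$. By Markov's inequality this is $\lesssim1$ on the window at $p'$. By (2), it is constant. It scales by $\lambda^{-2}$ under the action, so it is zero. Using $\omega=M_2/T$, the same holds for distinct even indices.

Thus every nonconstant monomial of $Z$ is a power of some $z_iz_j$ with $i$ odd and $j$ even. Up to an additive constant,
$$R(z)=\sum_{i\text{ odd},\ j\text{ even}}R_{ij}(z_iz_j).$$
For the six sides $\{\nu,\nu+1\}$ of the hexagon, the summand is
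$$R_\nu(w)=P_\nu(s_\nu w)-Z_\nu(w),\qquad Z_\nu\in\mathbb Z[w].$$
For the three diagonals, $R_{ij}$ is itself an integer polynomial.

Put $\mathscr D=w\,d/dw$. Apply Markov's inequality to $z_i\partial_iR$, $z_j\partial_jR$ and $z_iz_j\partial_i\partial_jR$ on the box $z_i=p_i(1+O(1/T))$. On this box,
$$\sum_j(\mathscr DR_{ij})(z_iz_j)\lesssim T,\qquad\sum_i(\mathscr DR_{ij})(z_iz_j)\lesssim T,\qquad(\mathscr D^2R_{ij})(z_iz_j)\lesssim T^2.\tag{7}$$

**Step 4: removing the diagonals.** Suppose $W\in\mathbb Z[w]$ satisfies $\mathscr D^2W\lesssim T^2$ on an interval of length $\asymp H/S$ at height $\asymp X/S$. Then
$$W(w)=cw+\text{constant},\qquad c\lesssim\rho.\tag{8}$$
Indeed, the integer polynomial $w^{-1}\mathscr D^2W$ is $\lesssim\rho$ there. If it were nonconstant, it would take a value of size $\gg H/S\ge J\rho$.

Put $t_\nu=(\mathscr DR_\nu)(X/s_\nu)$ and $U=J^3\rho$. The polynomial $P_\nu$ does not depend on $\mathbf s$. If two tuples of $\mathcal E'$ have the same $s_\nu$, then by (7) the difference of their polynomials $Z_\nu$ satisfies (8). Hence, *for given $s_\nu$, there are at most $U$ possible values of $t_\nu$.* Also $\mathscr DR_\nu-t_\nu\lesssim T$ on $I/s_\nu$, by (7).

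By (8), each diagonal term is linear. Let $c\lesssim\rho$ be the integer coefficient of $z_2z_5$. Since $p_2p_5=(p_2p_3)(p_4p_5)/(p_3p_4)$, the relation (7) at the vertex $2$ reads
$$t_1+t_2+c\,\frac{Xs_3}{s_2s_4}\lesssim T.$$
If $c\ne0$, changing $s_4$ changes the last term by $\gg X/S^2\ge TJ$. So $s_1,s_2,s_3$ and the at most $U^3$ choices of $(t_1,t_2,c)$ determine $s_4$. By (E2) and (3), the number of such tuples with $\gcd(s_5,s_6)\le J$ is
$$\ll J^5U^3S^3\ll\mathcal N/J.$$

By (4) and the divisor bound, the number of all tuples with $\gcd(s_5,s_6)>J$ is at most
$$X^{o(1)}\sum_{J<a\le2S}\frac{S^3}a\Big(1+\frac{S^3}{aT}\Big)\ll X^{o(1)}\mathcal N/J.$$
The other two diagonals are symmetric. After discarding these tuples, we still have $|\mathcal E'|\gtrsim\mathcal N$, and all diagonal terms are constant.

Now (7) gives $t_\nu+t_{\nu+1}\lesssim T$ for every $\nu$. Writing $G_\nu(n)=P_\nu(n)-Z_\nu(n/s_\nu)$, we obtain
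$$nG_\nu'(n)-(-1)^{\nu-1}t_1\lesssim T\qquad(n\in I).\tag{9}$$

**Step 5: conclusion in case (a).** By (E1), some remaining tuple has $\gcd(s_1,s_3)\lesssim1$. Here $P_1=P_3=qP$, and $G_1-G_3$ has oscillation $\lesssim1$ on $I$ by (9). Lemma 7 shows that $e(Z_1(n/s_1)/q)$ has period $\lesssim1$.

We have $P(n)=Z_1(n/s_1)/q+G_1(n)/q$, and $G_1(n)-t_1\log n$ has derivative $\lesssim1/H$ on $I$. Extrapolating the polynomial in (9) to $n=0$ by (P) gives $|t_1|\le X^{O(1)}$. So $\varphi$ is structured, with $t=2\pi t_1/q$.

**Step 6: conclusion in case (b).** Relabel so that $P_1=0$. By (8), $t_1=cX/s_1$ for an integer $c\lesssim\rho$.

If $c\ne0$, the relation $t_1-t_3\lesssim T$ shows that $(s_3,t_3,c)$ determines $s_1$. This allows $O(U^2S)$ pairs $(s_1,s_3)$. Since
$$U^2/S\le J^8T^{9/2}/X^2\le1/J,$$
(E1) lets us discard these tuples.

For the remaining tuples $t_1=0$, so every $G_\nu$ has oscillation $\lesssim1$ on $I$. Choose $\nu$ with $\eta_\nu$ nontrivial. By (E1), $s_\nu$ takes $\gtrsim S$ values. Lemma 7 shows that $q\eta_\nu\circ g$ is flat for some $1\le q\lesssim1$. ∎

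## 7. The twists $n^{it}$

**Proposition 10.** *Let $f\in\{\mu,\Lambda-\Lambda^\sharp\}$ and $|t_0|\le X^{O(1)}$. For every progression $\mathcal P\subset I$, the sum $\sum_{n\in\mathcal P}f(n)n^{it_0}$ is negligible.*

We need two lemmas. A Dirichlet polynomial of *length* $N$ means $\sum_{n\asymp N}a_nn^{it}$ with divisor-bounded coefficients. It is *medium* if it equals $\sum\chi(n)n^{it}$ over a subinterval of $[N,2N]$, where $X^{0.24}\le N\le X^{0.33}$ and $\chi$ is a character of modulus $\lesssim1$.

**Lemma 11.** *Let $D$ be a product of $O(1)$ Dirichlet polynomials $D_j$ of lengths $X^{\nu_j}$, where $\prod X^{\nu_j}\asymp X$ and*
$$\nu_j\in[10^{-4},0.245]\cup[0.33,0.495].$$
*Let $\mathcal T$ be a measurable subset of an interval of length $O(X^{3/7})$, on which $|D|\le X\log^{-A}X$. Then*
$$\int_{\mathcal T}|D(t)|\,dt\ll X(\log X)^{C-A/1000},$$
*with $C$ independent of $A$. If $|t|\le X^{3/7}$ on $\mathcal T$, we may also allow factors $D_j$ that are a medium polynomial times a polynomial of length at most $X^{0.002}$.*

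*Proof.* The set where $|D|\le X^{0.55}$ contributes $O(X^{0.98})$. For $0.55\le\sigma\le1$, consider $R$ one-separated points where $|D|\asymp X^\sigma$. It suffices to show that $R\lesssim X^{0.999(1-\sigma)}$.

After pigeonholing, $|D_j|\gg X^{\nu_j\sigma}$ at these points for a fixed $j$. Some bounded power of $D_j$ has length $X^\nu$ with $0.33\le\nu\le0.495$. The mean value theorem, Huxley's estimate [IK, Chapter 9] and the Guth–Maynard estimate [GM, Theorem 1.1] give respectively
$$R\lesssim X^{2\nu(1-\sigma)}+X^{3/7+\nu(1-2\sigma)},\tag{10}$$
$$R\lesssim X^{2\nu(1-\sigma)}+X^{3/7+\nu(4-6\sigma)},\tag{11}$$
$$R\ll X^{o(1)}\big(X^{2\nu(1-\sigma)}+X^{\nu(18/5-4\sigma)}+X^{3/7+\nu(12/5-4\sigma)}\big).\tag{12}$$
For $\sigma\ge0.85$, (11) gives $R\lesssim X^{0.99(1-\sigma)}$. In the other ranges we use the following bounds.

| Range of $\sigma$ | Bound used |
|---|---|
| $[0.55,0.7]$ | (10) |
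| $[0.7,0.75]$ | (12) if $\nu\le0.37$, otherwise (10) |
| $[0.75,0.8]$ | (12) if $\nu\le0.4$, otherwise (10) |
| $[0.8,0.85]$ | (12) |

In each case every exponent is at most $1-\sigma-0.001$. The exponents are linear in each of $\sigma$ and $\nu$, so it suffices to check this at the endpoints.

For the last assertion, let $D'$ be medium of length $N$. The fourth moment of Dirichlet $L$-functions shows that $|D'|\ge Y\ge1$ holds at
$$\lesssim X^{3/7}N^2Y^{-4}+N/Y$$
one-separated points with $|t|\le X^{3/7}$; see the proof of [MPPTW, Lemma 2.3(ii)]. Bounding the short factor trivially gives
$$R\lesssim X^{3/7+0.008-0.24(4\sigma-2)}+X^{\nu_j(1-\sigma)},$$
which suffices. ∎

The next lemma replaces the fourth moment at large heights.

**Lemma 12.** *Let $D_1$ have length $M\le X$, and let $D_2$ be medium of length $N$, with $MN\gg TJ$. If $TJ^3\le|t_1|\le X^{O(1)}$, then for some fixed $c>0$,*
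$$\int_{|t-t_1|\le T}|D_1(t)D_2(t)|^2\,dt\ll(MN)^2X^{-c}.$$

*Proof.* Insert a nonnegative majorant with smooth, compactly supported Fourier transform $w$. The integral is at most $TX^{o(1)}\sum_{m,m'\asymp M}|\Sigma(m,m')|$, where
$$\Sigma(m,m')=\sum_{n,n'}\chi(n)\overline\chi(n')(n/n')^{it_1}\,w\Big(T\log\frac{mn}{m'n'}\Big).$$
The support of this sum lies in $O(1)K$, where
$$K=\{(u,u'):|u|,|u'|\le N,\ |mu-m'u'|\le MN/T\},\qquad\operatorname{vol}K\asymp N^2/T.$$

Apply (L) with $Y=J^{1/2}$. A vector $(k,k')$ counted by $b$ satisfies
$$k,k'\ll J^{1/2}T/N,\qquad km'+k'm\ll J^{1/2}M/N.$$
In particular $kk'\ne0$. Choose $k$, $m'$ and the value of $km'+k'm$, and use the divisor bound. This gives
$$\sum_{m,m'}b\ll X^{o(1)}\frac{J^{1/2}TM}N\Big(1+\frac{J^{1/2}M}N\Big).$$
So the pairs with $b>0$ contribute $\ll X^{o(1)}(J^{1/2}TMN+JTM^2)$ to the integral. This is acceptable, since $MN\gg TJ$ and $N^2\ge TJ^2$.

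Now suppose $b=0$. Put $L=J^{1/4}$, and let $q$ be the modulus of $\chi$. Every point of $\mathbb R^2$ is within $K$-distance $\lesssim L^{-2}$ of $q\mathbb Z^2$. We can therefore choose $(u,u')\in q\mathbb Z^2$ with
$$u=(1+o(1))\frac NL,\qquad mu-m'u'=(C_3+o(1))\frac{MN}{TL}.$$
If $C_3$ is large, then throughout the support of the sum,
$$\frac un\asymp\frac{u'}{n'}\asymp\frac1L,\qquad\frac un-\frac{u'}{n'}\asymp\frac1{TL}.$$

Average $\Sigma$ over shifts by $j(u,u')$ with $1\le j\le L^{0.9}$. These shifts have $K$-norm $O(L^{-0.1})$ and preserve the characters. Freezing the weight and the interval cutoffs costs $O(L^{-0.1}N^2/T)$.

The remaining phase is $t_1\log\frac{n+ju}{n'+ju'}$. Its $k$th derivative in $j$ has size $\asymp\delta_k:=|t_1|T^{-1}L^{-k}$. Choose a bounded $k\ge2$ with $L^{-1.1}<\delta_k\le L^{-0.1}$, and put $\kappa=2^{k-1}$. Van der Corput's $k$th derivative test bounds the average over $j$ by
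$$\ll\delta_k^{1/(2\kappa-2)}+L^{-1.8/\kappa}\delta_k^{-1/(2\kappa-2)}\ll L^{-c'}.$$
Thus $\Sigma\ll X^{-2c}N^2/T$ for some $c>0$. Summing over $m,m'$ completes the proof. ∎

*Proof of Proposition 10.* If $|t_0|\le TJ^4$, then $n^{it_0}$ varies by $O(1/J)$ on intervals of length $H/J^5$. This case reduces to $t_0=0$ with a smaller $\varepsilon$. So we may assume that $t_0=0$ or $|t_0|>TJ^4$.

Extract the common factor of the residue and the modulus, and expand in characters. For $\Lambda-\Lambda^\sharp$ the nonreduced classes are negligible. For $\mu$ the extraction rescales $X$ by a factor $\lesssim1$. It remains to treat $f(n)\chi(n)n^{it_0}$ on a subinterval of $I$.

At a cost $O(H\log^{-A}X)$, replace the cutoff by $\psi(T\log(n/X))$. Here $\psi$ is smooth and supported on $[0,1]$, with $|\psi|\le1$ and each derivative $\lesssim1$. Write $\psi(x)=\int\widehat\psi(u)e^{iux}du$. For a component $c$ and $1\le Y\le T$, put $D(t)=\sum c(n)\chi(n)n^{it}$ and
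$$\mathcal S(Y)=Y\sum_nc(n)\chi(n)n^{it_0}\psi\Big(Y\log\frac nX\Big)=\int\widehat\psi(t/Y)X^{-it}D(t_0+t)\,dt.$$
The range $|t|>TJ$ may be discarded, by the decay of $\widehat\psi$.

Every Heath-Brown component has a factor of length $\gg X^{1/20}$. The Vinogradov–Korobov region, Siegel's theorem and van der Corput's estimates give the standard bound
$$|D(t)|\le X\log^{-A'}X\qquad(T_0\le|t|\le X^{O(1)}).\tag{13}$$
Here $A'$ is arbitrary and $T_0$ is a sufficiently large power of $\log X$; see [MSTT, Lemma 3.9].

When we apply Lemma 11 to the individual factors of a component, we first merge all those shorter than $X^{10^{-4}}$ into one of the others. Their product has length at most $X^{0.002}$.

*The case $|t_0|>TJ^4$.* We show that each component contributes negligibly.

For Type III, apply Lemma 11 and (13) to the three groups. This is allowed because $X^{1/7}\ll S\le X^{0.22}$ and $X^{0.35}\ll M_i\le X^{3/7}$.

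For Type II with no medium factor, apply them to the individual factors. If there is a medium factor, apply Cauchy–Schwarz on intervals of length $2T$. Use Lemma 12 for the group containing that factor, and the mean value theorem for the other group. Each interval contributes $O(X^{1-c'})$. We sum these contributions using $\widehat\psi(u)\lesssim(1+u^2)^{-1}$.

For Types I and I$_3$, including the approximation to $\Lambda^\sharp$, we work with the sum directly. Let $P$ be a Taylor polynomial approximating $\frac{t_0}{2\pi}\log n$ and its first two derivatives within $X^{-2}$ on $I$. If the contribution were not negligible, the component would correlate with $e(P)$. By (M) or Proposition 8, $qP-W$ would have oscillation $\lesssim1$ for some $1\le q\lesssim1$ and $W\in\mathbb Z[n]$.

Since $\mathscr D^2\log n=0$, Markov's inequality would then give $n^{-1}\mathscr D^2W\lesssim T^2/X\le X^{-1/7}$ on $I$. This integer polynomial must vanish, so $W$ is constant. It follows that $t_0\lesssim T$, a contradiction.

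*The case $t_0=0$.* Put $Y=T_0^3$. We claim that every Heath-Brown component satisfies
$$\mathcal S(T)-\mathcal S(Y)\ll X\log^{-A}X.\tag{14}$$

For Type I, keep the smooth weight $w_1$ on the long variable, and let $a$ be the product of the other variables. Sum over the long variable in residue classes. For $Y'\in\{Y,T\}$ we get
$$Y'\sum_m\chi(m)w_1(m)\psi\Big(Y'\log\frac{am}X\Big)-(\mathbb E\chi)\frac Xa\,w_1\Big(\frac Xa\Big)\int\psi\ \lesssim\ \frac X{aY'}+Y',$$
where $\mathbb E\chi$ is the mean of $\chi$. The main term does not depend on $Y'$. Summing over $a\ll H/J$ gives (14).

For the other components, all lengths are below $TJ$. Lemma 11, including its last assertion, and (13) handle $T_0\le|t|\le TJ$. On $|t|\le T_0$ we have $\widehat\psi(t/T)-\widehat\psi(t/Y)\ll T_0/Y$, so this range contributes $\lesssim X/T_0$. This proves (14).

Now sum over the components and apply the Siegel–Walfisz theorem to the long sums $\mathcal S(Y)$. Up to $O(X\log^{-A}X)$, their total is $0$ for $\mu$ and $1_{\chi\text{ principal}}X\int\psi$ for $\Lambda$. By the fundamental lemma of the sieve, the normalized short sum for $\Lambda^\sharp$ has the same value as that for $\Lambda$, up to the same error. ∎

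## 8. Proof of Theorem 1

We use the standard induction on dimension, as in [MSTT, §4]. The assertion is that the sum is negligible whenever the complexity and the Lipschitz norm are $\lesssim1$. Dimension zero is Proposition 10 with $t_0=0$.

Suppose that the sum has size $\gtrsim H$. By Fourier expansion along the centre, we may assume that $|F|\le1$ and that $F$ has a central frequency $\xi$ of size $\lesssim1$. If $\ker\xi$ has positive dimension, then $F$ descends to a nilmanifold of smaller dimension and complexity $\lesssim1$. This contradicts the induction hypothesis.

Otherwise the centre is one-dimensional and $\xi\neq0$. Up to a constant factor, $\varphi(n)=F(g(n)\Gamma)$ is then a test function, and some component of $f$ correlates with it. By Lemma 3, (M), and Propositions 8 and 9, $\varphi$ is structured.

In case (a), partial summation in each residue class contradicts Proposition 10.

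In case (b), $\eta\circ g$ is flat for a nontrivial horizontal character $\eta$ of size $\lesssim1$. By [GT, Proposition 9.2], we can write $g=g_{\rm sm}g'g_{\rm rat}$ with $g'$ taking values in $\ker\eta$, and with smoothness and rationality parameters $\lesssim1$. Split $\mathcal P$ into $\lesssim1$ progressions on which $g_{\rm sm}$ is almost constant and $g_{\rm rat}\Gamma$ is constant. On one of them, $f$ has correlation $\gtrsim H$ with a nilsequence on a rational conjugate of $\ker\eta$. This nilsequence has smaller dimension, and its complexity and Lipschitz norm are $\lesssim1$. This again contradicts the induction hypothesis. ∎
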